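\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cY{\mathcal{Y}}
\def\eps{\varepsilon}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ud}{\mathrm{\,d}}
\newcommand{\vd}{\mathrm{d}}
\newcommand{\eee}{\mathrm{e}}

\title[Type II blow-up with a given asymptotic profile]{Uniqueness of type II blow-up with a given asymptotic profile for the radial energy critical wave equation in dimension three}
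\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study radial solutions of the focusing quintic wave equation on $\bR^{1+3}$ which blow up by concentrating a bubble.
We prove that the asymptotic profile determines such a solution up to one real parameter.
For an arbitrary radial profile of finite energy, the set of corresponding blow-up solutions is either empty or a line,
and any two of them approach each other at the rate dictated by the negative eigenvalue of the linearized operator.
Nothing is assumed about regularity or about the blow-up speed.
We also show that every profile carries a generalized solution, whose bubble may collapse and reappear, and which is unique when no true blow-up solution exists.
This gives a continuation past the blow-up time which keeps the bubble.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
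This paper is about radial solutions of the energy critical wave equation in three space dimensions,
\begin{equation}
\label{eq:nlw}
\partial_t^2 u = \Delta u + u^5. \tag{NLW}
\end{equation}
We write $r$ for the radial variable, $\bs u = (u, \partial_t u)$, and $\cE$ for the space of radial pairs in $\dot H^1(\bR^3)\times L^2(\bR^3)$.
Solutions are understood to be continuous in time with values in $\cE$, and to belong to $L^5_tL^{10}$ on compact time intervals; see \cite{KM} for the Cauchy theory.
The nonzero radial stationary solutions are $\pm\bs W_\lambda = (\pm W_\lambda, 0)$, where
\[
W_\lambda(r) = \lambda^{-1/2}W(r/\lambda),\qquad W(r) = (1 + r^2/3)^{-1/2},\qquad \lambda > 0.
\]
The operator $-\Delta - 5W^4$ has a single negative eigenvalue $-\nu^2$, with $\nu > 0$.

A finite time blow-up is of \emph{type II} if the norm in $\cE$ stays bounded. We always place the blow-up time at $t = 0$.
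Given $\bs u_0^* \in \cE$, let $\cB(\bs u_0^*)$ be the set of maximal radial solutions which blow up at $t = 0$ and satisfy
\begin{equation}
\label{eq:bubble}
\lim_{t\to 0^-}\|\bs u(t) - \iota\bs W_{\lambda(t)} - \bs u_0^*\|_\cE = 0,\qquad \lim_{t \to 0^-}\lambda(t) = 0,
\end{equation}
for some sign $\iota \in \{-1, 1\}$ and some continuous function $\lambda > 0$. One calls $\bs u_0^*$ the \emph{asymptotic profile}, or the \emph{radiation}.
Duyckaerts, Kenig and Merle \cite{DKM4} proved that every radial type II solution splits into a profile and finitely many bubbles,
and a recent preprint of Shen \cite{Shen2} shows that there is only one bubble. Thus \eqref{eq:bubble} covers all radial type II blow-up.
Our proofs use neither result.

Let $\bs u^*$ be the solution with $\bs u^*(0) = \bs u_0^*$. By finite speed of propagation, each $\bs u \in \cB(\bs u_0^*)$ satisfies $u = u^*$
for $r \geq |t|$ and $|t|$ small, see \cite[Section 3]{DKM1}. The question is how much $\bs u_0^*$ says about $\bs u$ inside the light cone.
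Jendrej \cite{J16} showed that a sufficiently regular profile bounds the blow-up speed and constrains the sign of the bubble.
For co-rotational wave maps, Jendrej, Lawrie and Rodriguez \cite{JLR} found the exact speed for a class of power-like profiles,
and conjectured that these profiles determine the solution itself. They called this the \emph{Radiative Uniqueness Conjecture},
and pointed out that it would single out a continuation past the singularity.

\subsection{Statement of the results}
We solve the corresponding problem for \eqref{eq:nlw}, for all radial profiles in the energy space.
The negative eigenvalue creates one degree of freedom, and there is no other.

\begin{mainthm}
\label{thm:line}
Let $\bs u_0^* \in \cE$, and suppose that $\cB(\bs u_0^*)$ is not empty.
\begin{enumerate}
\item There is a bijection $\bR \ni a \mapsto \bs u^a \in \cB(\bs u_0^*)$ which is continuous in the following sense.
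For each $A > 0$ there is $t_A < 0$ such that the solutions $\bs u^a$, $|a| \leq A$, exist on $[t_A, 0)$,
and $a \mapsto r(u^a - u^*)$ is continuous from $[-A, A]$ to $L^\infty([t_A, 0)\times\bR^3)$.
\item Let $\bs u \neq \wt{\bs u}$ belong to $\cB(\bs u_0^*)$, with parameters $(\iota, \lambda)$ and $(\wt\iota, \wt\lambda)$, and fix $t_0 < 0$ close to $0$.
Then $\wt\iota = \iota$ and, as $t \to 0^-$, we have $\wt\lambda(t)/\lambda(t) \to 1$ and
\begin{equation}
\label{eq:rate}
\sup_{t\leq s < 0}\big\|r\big(u(s) - \wt u(s)\big)\big\|_{L^\infty} = \exp\Big({-}(\nu + o(1))\int_{t_0}^t\frac{\vd s}{\lambda(s)}\Big).
\end{equation}
\end{enumerate}
\end{mainthm}

\begin{remark}
The parameter is the component of the solution along the stable eigendirection at any one time close to $0$.
Two solutions with the same profile for which this number agrees are identical, see Corollary~\ref{cor:cone}.
The right hand side of \eqref{eq:rate} is eventually smaller than any power of $|t|$ or of $\lambda(t)$.
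\end{remark}

The second theorem explains what happens for the remaining profiles. Inside the light cone we use the variables
\[
\tau := -t - r,\qquad x := 2r,\qquad w := \kappa ru,\qquad \kappa := (4/3)^{1/4}.
\]
The level sets of $\tau$ are backward light cones, and \eqref{eq:nlw} becomes
\begin{equation}
\label{eq:w}
(\partial_\tau - \partial_x)w_x = 3x^{-4}w^5,\qquad w(\tau, 0) = 0.
\end{equation}
The profile enters only through the data $w(0, \cdot) = w^*(0, \cdot)$, where $w^* := \kappa ru^*$. The bubble $\iota W_\lambda$ becomes
\[
\Phi_\mu(x) := \frac{\mu x}{\sqrt{x^2 + \mu^4}},\qquad \mu = \iota\kappa\sqrt{3\lambda}.
\]
For $x > 0$ this family is smooth across $\mu = 0$, so it makes sense to let $\mu$ vanish and change sign.
A \emph{generalized solution} is a germ at $\tau = x = 0$ of a solution of \eqref{eq:w} with these data, of the form $w = \Phi_{\mu(\tau)} + g$.
Here $\mu \in H^1$, $\mu(0) = 0$, and $g$ is a remainder of finite energy.
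At almost every time at which $\mu = 0$, we require that $u$ vanish at $r = 0$; without this condition $u^*$ itself would always qualify.
The precise formulation is Definition~\ref{def:gen}.

\begin{mainthm}
\label{thm:gen}
Every $\bs u_0^* \in \cE$ is the profile of a generalized solution, and exactly one of the following holds.
\begin{enumerate}
\item[(a)] For every generalized solution, $\mu(\tau) \neq 0$ for small $\tau > 0$.
The generalized solutions are then exactly the elements of the line $\cB(\bs u_0^*)$, and $\mu(-t) = (1 + o(1))\iota\kappa\sqrt{3\lambda(t)}$.
\item[(b)] The generalized solution is unique, its parameter $\mu$ vanishes along a sequence $\tau_n \to 0^+$, and $\cB(\bs u_0^*)$ is empty.
\end{enumerate}
In both cases, with $M(\tau) := \kappa\int_{-\tau}^0u^*(s, 0)\ud s$, we have
\begin{equation}
\label{eq:M}
\mu(\tau) = M(\tau) + o\Big(\max_{[0, \tau]}|M|\Big)\qquad\text{as }\tau \to 0^+.
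\end{equation}
\end{mainthm}

\begin{remark}
The trace $u^*(\cdot, 0)$ is locally square integrable, see \eqref{eq:duhamel}. We record \eqref{eq:M} because it often decides the alternative.
Case (a) holds if $|M(\tau)| \geq c\max_{[0, \tau]}|M| > 0$ for some $c > 0$ and all small $\tau > 0$.
This is so if $u^*$ is continuous near the vertex of the cone and $u_0^*(0) \neq 0$; then $\iota$ is the sign of $u_0^*(0)$.
Case (b) holds if $M(\tau)/\max_{[0, \tau]}|M|$ has a positive upper limit and a negative lower limit.
\end{remark}

\begin{remark}
By time reversal, Theorem~\ref{thm:gen} for the profile $(u_0^*, -\dot u_0^*)$ continues each $\bs u \in \cB(\bs u_0^*)$ to small positive times without discarding the bubble.
In case (b) the continuation is unique. In case (a) it is unique up to the parameter of Theorem~\ref{thm:line},
and it is a solution of \eqref{eq:nlw} with the same energy as $\bs u$.
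\end{remark}

\begin{remark}
The proofs depend on radial symmetry and on the dimension being three. We claim nothing about the dimensions $4$ and $5$, which are also treated in \cite{J16}, or about wave maps.
\end{remark}

\subsection{Related results}
Type II solutions of \eqref{eq:nlw} were constructed by Krieger, Schlag and Tataru \cite{KST}, and with further speeds in \cite{KS, DHKS}.
Kadar \cite{Kadar} recently built examples which are smooth up to the light cone.
Constructions from a prescribed profile were given by Jendrej \cite{J17} in dimension five, and in \cite{JLR} for wave maps.
In the other direction, Shen \cite{Shen1} proved that the profile of a radial type II solution of \eqref{eq:nlw} is never zero,
and Jendrej, Yin and Zhao \cite{JYZ} excluded smooth profiles for wave maps in equivariance classes at least two.
None of these works determines the set of all solutions with a given profile.

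The uniqueness theorems for concentrating solutions that we know of concern solutions without radiation:
minimal mass blow-up for Schr\"odinger equations \cite{Merle, RS}, and pure two-bubble wave maps \cite{JL}.
There the dynamics is known precisely before uniqueness is proved. In Theorem~\ref{thm:line} the scale $\lambda$ may oscillate wildly, and no expansion of the solution is available.
The closest analogue of our one-parameter family is the theorem of Duyckaerts and Merle \cite{DM} on the solutions $W^\pm$, which converge to $W$ in infinite time.
Krieger and Wong \cite{KW} considered weak solutions which pass a type II singularity by dropping the bubble.

Several of our tools have precedents. Shen \cite{Shen1, Shen2} uses maximal functions of radiation fields and the signed parameter $\iota\sqrt\lambda$,
and for zero profile he relates this parameter to an integral of the radiation field.
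Treating the linearized equation as a Volterra equation in time is in the spirit of Beceanu \cite{Bec}.
The shooting argument for the exponential mode is as in \cite{CMM}.

\subsection{Outline of the proof}
We regard \eqref{eq:w} as an evolution in $\tau$, starting from the light cone, and write $w = \Phi_\mu + g$ with an orthogonality condition on $g$.
In this time direction the stable mode of the bubble is the growing one. Its coefficient is called $\alpha$.

\emph{Step 1.} We show that $\mu' \in L^2$ and that $|g_x(\tau, x)| \leq P(\tau + x)$ with $P \in L^2$.
The underlying linear estimate holds for any time-dependent scale whose square root has a small derivative in $L^2$.

\emph{Step 2.} To compare two solutions we measure their difference half a derivative below the energy, by
\[
D = \sup_\tau\big(|\mu_1 - \mu_2| + \|\partial_x(g_1 - g_2)\|_{L^1}\big).
\]
The two bubbles need not have comparable sizes, so we linearize at the auxiliary scale $(|\mu_1| + D)^2$.
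Where $|\mu_1| \geq 2D$, both bubbles are comparable to this scale. Where $|\mu_1| < 2D$, each bubble contributes $O(D)$ separately and no cancellation is needed.
This bounds $g_1 - g_2$ by $\eps D + |\alpha_1 - \alpha_2|$, with $\eps$ small.

\emph{Step 3.} The remaining quantity $\mu_1 - \mu_2$ is controlled by the pairing of $g_x$ with the zero resonance of the linearized operator.
After adding $\mu/2$, this pairing is conserved up to quadratic terms, and these are integrable by Step 1.
We obtain $D \lesssim |\alpha_1 - \alpha_2|$, which is the uniqueness statement.

\emph{Step 4.} The estimates do not depend on a lower bound for $|\mu|$. We can therefore replace the scale $\mu^2$ by $\mu^2 + \delta^2$, solve the resulting regular system, and let $\delta \to 0$.

\subsection{Notation}
Implicit constants are absolute. Unless stated otherwise, $\eps > 0$ is smaller than a suitable absolute constant.
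We write $\|\cdot\|_q$ for the $L^q$ norm in one variable, and integrals in $x$ or $y$ are over $(0, \infty)$.
For the profiles $\varphi, \psi, U, Y, Y^*, Z$ of Section~\ref{ssec:lin}, and for expressions built from them, $f_\ell(x) := f(x/\ell)$. We also set
\[
\omega_\ell(x) := \frac{\ell^2}{(\ell + x)^3},\qquad [h]_\ell := \sup_{x > 0}\frac{|h(x)|}{\ell + x}.
\]
The Laplacian does not appear again, and from now on $\Delta f := f_1 - f_2$ denotes the difference of a quantity $f$ between two solutions.

\section{The proofs}
\subsection{The free equation in null coordinates}
Let $I = [\tau_1, \tau_2]$. The letters $g$ and $h$ denote continuous functions on $I\times[0, \infty)$ which vanish at $x = 0$.
We call $P \geq 0$ a \emph{majorant} of $g$ if
\[
|g(\tau, x') - g(\tau, x)| \leq \int_{\tau + x}^{\tau + x'}P\qquad\text{for all }\tau \in I,\ 0 \leq x \leq x',
\]
that is, if $|g_x| \leq P(\tau + x)$. Let $\|g\|_\cP$ be the least $L^2$ norm of a majorant. Note that $\|g_x(\tau)\|_2 \leq \|g\|_\cP$.

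If $(\partial_\tau - \partial_x)g_x = S$ for $x > 0$, then
\begin{equation}
\label{eq:duhamel}
g_x(\tau, x) = g_x(\tau_1, x + \tau - \tau_1) + \int_{\tau_1}^\tau S(\sigma, x + \tau - \sigma)\ud\sigma.
\end{equation}
This formula also defines the trace $g_x(\tau, 0)$ for almost every $\tau$. We write it as $g = g^0 + \cR S$, where $g^0$ is the solution for $S = 0$ and
\[
\cR S(\tau, x) := \int_{\tau_1}^\tau\int_{\tau - \sigma}^{\tau - \sigma + x}S(\sigma, \xi)\ud\xi\ud\sigma.
\]
The function
\[
S^\sharp(v) := \int_{\tau_1}^{\min(v, \tau_2)}|S(\sigma, v - \sigma)|\ud\sigma
\]
is a majorant of $\cR S$. It satisfies $\|S^\sharp\|_1 = \iint|S|$ and $\|S^\sharp\|_2 \leq \|S\|_{L^1_\tau L^2_x}$.
We call $|g_x(\tau_1, v - \tau_1)| + S^\sharp(v)$ the \emph{canonical majorant} of $g$; it also bounds the trace $g_x(v, 0)$.
For a test function $\chi(\tau, x)$, formula \eqref{eq:duhamel} gives
\begin{equation}
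\label{eq:test}
\frac{\vd}{\vd\tau}\int g_x\chi\ud x = \int\big(g_x(\chi_\tau - \chi_x) + S\chi\big)\ud x - g_x(\tau, 0)\chi(\tau, 0).
\end{equation}

\begin{lemma}
\label{lem:max}
Let $P$ be a majorant of $g$ with $\|P\|_2 \leq \eps$, where $\eps$ need not be small, and let $p$ be the uncentered maximal function of $P$.
Then $\|p\|_2 \lesssim \eps$, $|g| \leq \eps\sqrt x$, $|g| \leq xp(\tau)$, and
\[
\iint x^{-4}g^4 \lesssim \eps^4,\qquad \int x^{-4}|g|^5\ud x \lesssim \eps^4p(\tau),\qquad \|(x^{-4}g^4h)^\sharp\|_2 \lesssim \eps^4\|h\|_\cP.
\]
\end{lemma}
\begin{proof}
The first two bounds are the maximal theorem and the Cauchy--Schwarz inequality.
With $v = \tau + x$, the average of $P$ over $[\tau, v]$ is at most $\min(p(\tau), p(v))$, and it bounds $|g|/x$.
Hence $x^{-4}g^4 \leq p(\tau)^2p(v)^2$ and $x^{-4}|g|^5 \leq \eps^2p(\tau)p(v)^2$.
Likewise $x^{-4}g^4|h| \leq \eps^2p(\tau)^2p_h(v)$, where $p_h$ is the maximal function of a majorant of $h$. Integrating gives the result.
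\end{proof}

The next lemma treats sources localized at a moving scale.
\begin{lemma}
\label{lem:kernel}
Let $\rho \geq 0$ satisfy $\|\rho'\|_{L^2(I)} \leq 1$, and put $\ell = \rho^2$. Let $|S(\sigma, \xi)| \leq b(\sigma)\omega_{l(\sigma)}(\xi)$, where $0 \leq l \leq \ell$.
\begin{enumerate}
\item[(i)] If $l = \ell$, then $\|S^\sharp\|_2 \lesssim \|b\|_2$.
\item[(ii)] If $\rho > 0$ and $j \in \{0, 1\}$, then $\|\rho^j[\cR S]_\ell\|_2 \lesssim \|\rho^jb\|_2$ and $\sup_\tau\|\partial_x\cR S(\tau)\|_1 \lesssim \|\rho b\|_2$.
The first bound gains a factor $R^{-1}$ if the integral defining $\cR S$ is restricted to $\tau - \sigma \geq R(\ell(\tau) + \ell(\sigma))$.
\item[(iii)] If $\rho > 0$ and $Q$ is a majorant of $h$, then $\|[h]_\ell\|_2 \lesssim \|Q\|_2$ and $\|\rho[h]_\ell\|_2 \lesssim \|Q\|_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $\rho$ by constants outside $I$, and set
\[
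d := |\tau - \sigma|,\qquad \bar\ell := \ell(\tau) + \ell(\sigma),\qquad K(\tau, \sigma) := \bar\ell(\bar\ell + d)^{-2}.
\]
Since $|\rho(\tau) - \rho(\sigma)|^2 \leq d$, we have $\ell(\tau) + d \sim \ell(\sigma) + d \sim \bar\ell + d$. Moreover,
\[
K \lesssim \frac{\ell(\tau)}{(\ell(\tau) + d)^2} + \frac{(\rho(\tau) - \rho(\sigma))^2}{d^2},
\]
so Hardy's inequality gives $\int K\ud\sigma \lesssim 1$. Being symmetric, $K$ defines a bounded operator on $L^2$ by Schur's test.
As $\omega_{\ell(\sigma)}(d) \lesssim K$, this proves (i).

For (ii), note that $\omega_l$ is decreasing and that $l/(l + d)$ increases with $l$. Hence, for $l = l(\sigma)$,
\[
\int_d^\infty\omega_l \leq \frac{\ell(\sigma)^2}{(\ell(\sigma) + d)^2},\qquad
\frac{1}{\ell(\tau) + x}\int_d^{d + x}\omega_l \leq \frac{l^2}{(l + d)^2}\min\Big(\frac 1d, \frac{1}{\ell(\tau)}\Big) \lesssim \frac{\ell(\sigma)^2}{(\bar\ell + d)^3}.
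\]
The second inequality yields
\[
\rho(\tau)^j[\cR S(\tau)]_{\ell(\tau)} \lesssim \int\frac{\bar\ell}{\bar\ell + d}K(\tau, \sigma)\rho(\sigma)^jb(\sigma)\ud\sigma,
\]
which gives the first bound and its improvement. The first inequality and Cauchy--Schwarz give the second bound, because $\ell(\sigma)^3(\ell(\sigma) + d)^{-4} \lesssim K$.

The first part of (iii) is the maximal theorem. For the second, $[h(\tau)]_{\ell(\tau)} \leq \int Q(v)(\ell(\tau) + |v - \tau|)^{-1}\ud v$.
We conclude by Minkowski's inequality, since $\ell(\tau)(\ell(\tau) + |v - \tau|)^{-2} \lesssim K(v, \tau)$.
\end{proof}

\subsection{Properties of the linearized operator}
\label{ssec:lin}
Define
\[
\varphi(y) := \frac{y}{\sqrt{1 + y^2}},\qquad \psi(y) := \varphi - 2y\varphi' = \frac{y(y^2 - 1)}{(1 + y^2)^{3/2}},\qquad U(y) := \frac{15}{(1 + y^2)^2}.
\]
For $\ell = \mu^2$ we have $\Phi_\mu = \mu\varphi_\ell$, $\partial_\mu\Phi_\mu = \psi_\ell$ and $15x^{-4}\Phi_\mu^4 = \ell^{-2}U_\ell$.
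The function $\psi$ is the zero resonance: $\psi'' + U\psi = 0$, $\psi(0) = 0$, $\psi(\infty) = 1$ and $\psi' = O(y^{-3})$.

Since $\psi$ has one positive zero, the Dirichlet operator $-\partial_y^2 - U$ has exactly one negative eigenvalue. We call it $-k^2/4$; a change of variables gives $k = 2\sqrt3\,\nu$.
Let $\cY$ be a real eigenfunction, and put $Y := \eee^{ky/2}\cY$ and $Y^* := \eee^{-ky/2}\cY$. Then
\[
kY' = Y'' + UY,\qquad -kY^{*\prime} = Y^{*\prime\prime} + UY^*,\qquad Y(0) = Y^*(0) = 0.
\]
By standard ODE asymptotics, $Y$ is bounded, $Y' = O(y^{-4})$, and $Y^*$ decays exponentially with its derivatives.
Pairing the equation for $Y^*$ with $\psi$ gives $\int\psi'Y^* = 0$. We normalize $\cY$ so that $\int Y'Y^* = \frac k2\int\cY^2 = 1$.
We also fix $Z \in C_c^\infty((0, \infty))$ with $\int\psi'Z = 1$ and $\int Y'Z = 0$.

Introduce the linear forms and operators
\begin{gather*}
\alpha(f) := -\int fY^{*\prime},\qquad \zeta(f) := -\int fZ',\qquad \gamma(f) := \int f(Z'' + UZ) + \zeta(f), \\
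\cA f := Uf - \gamma(f)\psi',\qquad \cK f := \cA f - 2k\alpha(f)Y'.
\end{gather*}
Thus $\alpha(Y) = \zeta(\psi) = 1$ and $\alpha(\psi) = \zeta(Y) = 0$. If $f(0) = 0$, then $\alpha(f) = \int f'Y^*$, $\zeta(f) = \int f'Z$ and
\begin{equation}
\label{eq:pair}
\int(f'' + \cA f)Y^* = k\alpha(f),\qquad \int(f'' + \cA f)Z = -\zeta(f).
\end{equation}
The operator $\cA$ will be the linear part of the modulated equation. The extra term in $\cK$ turns the growing mode into a decaying one.

At scale $\ell > 0$ we set $\alpha_\ell(g) := \alpha(g(\ell\,\cdot))$, $\zeta_\ell(g) := \zeta(g(\ell\,\cdot))$, $\gamma_\ell(g) := \ell^{-1}\gamma(g(\ell\,\cdot))$ and
\[
\cA_\ell g := \ell^{-2}U_\ell g - \gamma_\ell(g)\partial_x\psi_\ell,\qquad \cK_\ell g := \cA_\ell g - 2k\ell^{-1}\alpha_\ell(g)\partial_xY_\ell.
\]
The decay of the profiles gives
\begin{equation}
\label{eq:Abound}
|\gamma_\ell(g)| + |\ell\partial_\ell\gamma_\ell(g)| \lesssim [g]_\ell,\qquad |\cA_\ell g| + |\ell\partial_\ell\cA_\ell g| + |\cK_\ell g| \lesssim [g]_\ell\,\omega_\ell.
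\end{equation}
For $\ell = 0$ we agree that $\psi_0 = 1$, and that $Y^*_0$, $\alpha_0$, $\gamma_0$, $\cA_0$ and $\ell^{-2}U_\ell$ vanish.
Since $y\psi'$ and $yY^{*\prime}$ belong to $L^2$, scaling shows that
\begin{equation}
\label{eq:lip}
\|\psi_{a^2} - \psi_{b^2}\|_2 + \|Y^*_{a^2} - Y^*_{b^2}\|_2 \lesssim |a - b|,\qquad |\psi_{a^2}(x) - \psi_{b^2}(x)| \lesssim |a - b|x^{-1/2}
\end{equation}
for all $a, b \geq 0$. The last bound uses $|y\psi'| \lesssim y^{-1/2}$.

Let $X$ be the space of continuous functions on $[0, \infty)$ with $\|f\|_X := [f]_1 < \infty$. For $s \geq 0$ put
\[
T_sf(y) := \int_s^{s + y}\cK f,\qquad\text{so that}\qquad \|T_s\|_{X\to X} \lesssim (1 + s)^{-2}.
\]
When $\ell \equiv 1$, the operator $\cR\cK_\ell$ is the convolution with $T$ in time.

\begin{lemma}
\label{lem:frozen}
For all $s_0 > 0$ and $f \in L^2(0, s_0; X)$ we have $\|f\|_{L^2X} \lesssim \|f - T*f\|_{L^2X}$.
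\end{lemma}
\begin{proof}
Let $H := L^2((1 + y)^{-4}\vd y) \supset X$. The operator $\cK$ maps $H$ to $L^2((1 + y)^4\vd y)$.
Hence $\|T_sf\|_\infty \lesssim (1 + s)^{-3/2}\|f\|_H$, and $T_sf(y)$ is H\"older continuous in $(s, y)$, uniformly for $\|f\|_H \leq 1$.
It follows that $\widehat T(z) := \int_0^\infty\eee^{-zs}T_s\ud s$ is compact on the complexification of $H$.
It is norm continuous for $\operatorname{Re}z \geq 0$, analytic for $\operatorname{Re}z > 0$, and tends to $0$ as $|z| \to \infty$.

We claim that $1 - \widehat T(z)$ is injective for $\operatorname{Re}z \geq 0$. Let $f = \widehat T(z)f$. Then $f$ is bounded, $f(0) = 0$, and
\[
f'(y) = \int_0^\infty\eee^{-zs}(\cK f)(y + s)\ud s = O(y^{-2}),\qquad zf' = f'' + \cK f.
\]
Pairing with $Y^*$ and $Z$, and using \eqref{eq:pair}, we get $(z + k)\alpha(f) = (z + 1)\zeta(f) = 0$. Thus $\alpha(f) = \zeta(f) = 0$ and $zf' = f'' + Uf - \gamma(f)\psi'$.

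If $z = 0$, pairing with $\psi$ gives $\gamma(f)\int\psi\psi' = \gamma(f)/2 = 0$. So $f$ is a multiple of $\psi$, and $\zeta(f) = 0$ forces $f = 0$.

If $z \neq 0$, put $f_1 := f + z^{-1}\gamma(f)\psi$ and $f_2 := \eee^{-zy/2}f_1$. Then $-f_2'' - Uf_2 = -\frac{z^2}{4}f_2$ and $f_2(0) = 0$.
When $\operatorname{Re}z > 0$, we have $f_2 \in L^2$, so $f_1$ is a multiple of $Y$, and $\alpha(f_1) = 0$ gives $f_1 = 0$.
When $z$ is imaginary, $f_2$ is a constant multiple of a real function, so $|f_1'|^2 = |f_2'|^2 + \frac{|z|^2}{4}|f_2|^2$.
The derivative of this quantity is bounded by a multiple of $U$ times the quantity itself. Since $U \in L^1$ and $f_1' \to 0$, we again get $f_1 = 0$.
In both cases $f$ is a multiple of $\psi$, hence zero. The claim is proved.

By the Fredholm alternative, $(1 - \widehat T(z))^{-1}$ exists and is uniformly bounded on the half-plane.
By the Paley--Wiener theorem, $1 - T*$ is invertible on $L^2(0, \infty; H)$.
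Solutions of the Volterra equation on $(0, s_0)$ are unique by Gronwall's lemma, so $\|f\|_{L^2H} \lesssim \|f - T*f\|_{L^2H}$ on $(0, s_0)$.
Finally, $\|T*f\|_{L^2X} \lesssim \|f\|_{L^2H}$.
\end{proof}

\begin{lemma}
\label{lem:invert}
Let $\rho > 0$, $\|\rho'\|_{L^2(I)} \leq \eps$, $\ell = \rho^2$ and $j \in \{0, 1\}$. If $\|h\|_\cP < \infty$, then
\[
\|\rho^j[h]_\ell\|_2 \lesssim \|\rho^j[h - \cR\cK_\ell h]_\ell\|_2.
\]
\end{lemma}
\begin{proof}
Put $s := \int_{\tau_1}^\tau\ell^{-1}$ and $f(s, y) := \rho(\tau)^{j - 1}h(\tau, \ell(\tau)y)$. Then $\|f\|_{L^2X} = \|\rho^j[h]_\ell\|_2$.
Let $s'$ correspond to the time $\sigma \leq \tau$, and let $d = \tau - \sigma$. In the new variables, $\cR\cK_\ell$ is the integral operator with kernel
\[
T(s, s')f(y) = \Big(\frac{\rho(\tau)}{\rho(\sigma)}\Big)^{j - 1}\int_{d/\ell(\sigma)}^{(d + \ell(\tau)y)/\ell(\sigma)}\cK f.
\]
Let $R \geq 1$ and $\eps\sqrt R \leq 1$. If $s - s' \leq R$, then $\int_\sigma^\tau|\rho'|/\rho \leq \eps\sqrt R$ by Cauchy--Schwarz. Therefore
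\[
\ell(\tau)/\ell(\sigma) = 1 + O(\eps\sqrt R),\qquad d/\ell(\sigma) = (s - s')(1 + O(\eps\sqrt R)),
\]
and $\|T(s, s') - T_{s - s'}\|_{X\to X} \lesssim \eps R^{3/2}$.

If $s - s' \geq R$, the same observation on $[s', s' + R]$ and on $[s - R, s]$ gives $d \gtrsim R(\ell(\tau) + \ell(\sigma))$.
By \eqref{eq:Abound} and Lemma~\ref{lem:kernel}(ii), this part of the operator has norm $O(R^{-1})$ on $L^2X$. So does the corresponding part of $T*$.

The two operators thus differ by $O(\eps R^{5/2} + R^{-1})$ in norm. We take $R$ large, then $\eps$ small, and apply Lemma~\ref{lem:frozen}.
\end{proof}

\subsection{Modulation}
\label{ssec:mod}
Let $\delta \geq 0$. Given a function $\mu(\tau)$, we put
\[
\ell = \rho^2 := \mu^2 + \delta^2,\qquad \Phi := \mu\varphi_\ell,\qquad N := 3x^{-4}\big((\Phi + g)^5 - \Phi^5 - 5\Phi^4g\big),
\]
with $\rho \geq 0$. A \emph{flow} on $I$ is a pair $(\mu, g)$ with $\mu \in H^1(I)$ and $\|g\|_\cP < \infty$ such that
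\begin{equation}
\label{eq:flow}
(\partial_\tau - \partial_x)g_x = S := \ell^{-2}U_\ell g - \mu'\partial_x\psi_\ell + N\quad\text{for }x > 0,\qquad \zeta_\ell(g) = 0\quad\text{when }\ell > 0.
\end{equation}
For $\delta = 0$, the differential equation says exactly that $w = \Phi_\mu + g$ solves \eqref{eq:w}. Positive values of $\delta$ are needed only in Section~\ref{ssec:constr}.

Consider a flow with $\|g\|_\cP \leq \eps$, and let $p$ be as in Lemma~\ref{lem:max}.
We have $|\Phi| \leq |\mu|$ and $|\Phi| \lesssim \rho x/(\ell + x) \leq \sqrt x$, hence $\int x^{-2}\Phi^2\ud x \lesssim 1$. By Lemma~\ref{lem:max},
\begin{equation}
\label{eq:Theta}
\Theta := x^{-4}(\Phi^2g^2 + g^4)\qquad\text{satisfies}\qquad\iint\Theta \lesssim \eps^2.
\end{equation}
From $|N| \lesssim x^{-4}(|\Phi|^3g^2 + |g|^5)$ and $|\Phi|^3g^2 \leq \eps\Phi^4|g| + \eps^{-3}|g|^5$ we obtain
\begin{equation}
\label{eq:N}
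|N| \lesssim \min(\sqrt x\,\Theta,\ \eps^2x^{-3/2}),\qquad |N| \lesssim \eps p\,\omega_\ell + \eps^{-3}x^{-4}|g|^5,\qquad \int|N|\ud x \lesssim \eps p.
\end{equation}

Where $\ell > 0$, differentiating the constraint by means of \eqref{eq:test} gives
\begin{equation}
\label{eq:mu}
\mu' = \Gamma(\mu, g) := \frac{1}{1 + e}\Big(\gamma_\ell(g) + \int NZ_\ell\ud x\Big),\qquad e := \frac{2\mu}{\ell}\int g_x(yZ')_\ell\ud x.
\end{equation}
Here $[g]_\ell \leq \min(p, \eps/\rho)$, $|e| \lesssim \rho[g]_\ell \leq \eps$ and $\int|NZ_\ell|\ud x \lesssim \eps[g]_\ell$.
On $\{\ell = 0\}$ we have $\mu' = 0$ almost everywhere. Setting $q := \mu' - \gamma_\ell(g)$, we find
\begin{equation}
\label{eq:mubound}
|\mu'| \lesssim \min(p, \eps/\rho),\qquad |q| \lesssim \eps p,\qquad \|\rho'\|_2 \leq \|\mu'\|_2 \lesssim \eps,\qquad |\ell'| \lesssim \eps.
\end{equation}
Together with Lemmas~\ref{lem:max} and \ref{lem:kernel}(i), this shows that
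\begin{equation}
\label{eq:S}
S = \cA_\ell g - q\,\partial_x\psi_\ell + N,\qquad \int|S|\ud x \lesssim p,\qquad \|S^\sharp\|_2 \lesssim \eps.
\end{equation}
In particular, the canonical majorant $P$ satisfies $\|P\|_2 \lesssim \eps$. Integrating \eqref{eq:flow} in $x$, we also get
\begin{equation}
\label{eq:out}
|(\partial_\tau - \partial_x)g(\tau, x)| = \Big|\int_0^xS(\tau, \xi)\ud\xi - g_x(\tau, 0)\Big| \lesssim P(\tau) + p(\tau).
\end{equation}

The coefficient of the growing mode is $\alpha(\tau) := \alpha_{\ell(\tau)}(g(\tau))$. It satisfies $|\alpha| \lesssim \eps\rho$. Where $\ell > 0$, \eqref{eq:test} and \eqref{eq:pair} give
\begin{equation}
\label{eq:alpha}
\alpha' = \frac k\ell\alpha + \int NY^*_\ell\ud x - \frac{2\mu\mu'}{\ell}\int g_x(yY^{*\prime})_\ell\ud x.
\end{equation}
The last term is $O(\eps|\mu'|)$, and $|Y^*_\ell| \lesssim \min(1, x/\ell)$. So \eqref{eq:N} and \eqref{eq:mubound} yield
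\begin{equation}
\label{eq:alphabound}
\Big|\alpha' - \frac k\ell\alpha\Big| \lesssim \eps\min\Big(p, \frac\eps\rho\Big),\qquad \Big|\Big(\frac\alpha\rho\Big)' - \frac k\ell\cdot\frac\alpha\rho\Big| \lesssim \frac{\eps^2}{\ell}.
\end{equation}

\begin{proposition}
\label{prop:apriori}
Let $(\mu, g)$ be a flow on $I$ with $\ell > 0$. If $\|g_x(\tau_1)\|_2 \leq \eps$ and $|\alpha| \leq \eps\rho$ on $I$, then $\|g\|_\cP \lesssim \eps$.
\end{proposition}
\begin{proof}
Let $\eta = \eta(\tau)$ be the $L^2$ norm of the canonical majorant on $[\tau_1, \tau]$.
The scale $\ell$ is bounded above and below on $I$, and $|N| \lesssim \ell^{-2}U_\ell|g| + x^{-4}|g|^5$. So $\eta$ is finite by Lemma~\ref{lem:max}, and hence continuous.
Since $\eta(\tau_1) \leq \eps$, it is enough to prove that $\eta \lesssim \eps + \eta^2$ as long as $\eta$ is small.
We work on $[\tau_1, \tau]$ and use the estimates above with $\eta$ in place of $\eps$.

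By \eqref{eq:mubound} and \eqref{eq:alphabound}, $(\alpha^2/\ell)' \geq k\alpha^2/\ell^2 - C\eta p|\alpha|/\ell$.
Integrating and using $\alpha^2/\ell \leq \eps^2$, we get $\|\alpha/\ell\|_2 \lesssim \eps + \eta^2$.
By \eqref{eq:N}, \eqref{eq:mubound} and \eqref{eq:S}, the function $F := S - \cK_\ell g$ satisfies
\[
|F| \lesssim (|\alpha|/\ell + \eta p)\,\omega_\ell + \eta^{-3}x^{-4}|g|^5,\qquad\text{hence}\qquad\|F^\sharp\|_2 \lesssim \eps + \eta^2.
\]
Now $g - \cR\cK_\ell g = g^0 + \cR F$. Lemma~\ref{lem:kernel}(iii) and Lemma~\ref{lem:invert} with $j = 0$ give $\|[g]_\ell\|_2 \lesssim \eps + \eta^2$.
By \eqref{eq:Abound} and Lemma~\ref{lem:kernel}(i), the same bound holds for $\|(\cK_\ell g)^\sharp\|_2$, and thus for $\eta$.
\end{proof}

We next derive the almost conservation law attached to the resonance. Let $I = [0, \tau_0]$, and assume that $g_x(0) \in L^1$.
By \eqref{eq:duhamel} and \eqref{eq:S}, $g_x(\tau)$ is bounded in $L^1$. Define
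\[
m := \frac\mu2 + \int g_x\psi_\ell\ud x,\qquad n := -\frac{2\mu}{\ell}\int g_x(y\psi')_\ell\ud x,\qquad J(\tau) := \int_0^\tau\mathbf 1_{\{\ell(\sigma) = 0\}}g_x(\sigma, 0)\ud\sigma,
\]
with $n := 0$ when $\ell = 0$. An integration by parts shows that $|n| \lesssim \rho[g]_\ell \leq \min(\eps, \rho p)$.

\begin{lemma}
\label{lem:m}
If $\|g\|_\cP \leq \eps$ and $g_x(0) \in L^1$, then
\begin{equation}
\label{eq:m}
m(\tau) + J(\tau) = m(0) + \int_0^\tau\Big(\int N\psi_\ell\ud x + \mu'n\Big)\ud\sigma.
\end{equation}
\end{lemma}
\begin{proof}
On $\{\ell > 0\}$, apply \eqref{eq:test} with $\chi = \psi_\ell$. The terms linear in $g$ cancel because $\psi'' + U\psi = 0$, and $\int\psi_\ell\,\partial_x\psi_\ell\ud x = \frac12$.
Thus $m' = \int N\psi_\ell\ud x + \mu'n$ there.

By \eqref{eq:test} with $\chi = 1$, the function $m_0 := \int g_x\ud x$ is absolutely continuous on $I$, and $m_0' = \int S\ud x - g_x(\tau, 0)$.
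By \eqref{eq:lip}, $|m - m_0| \lesssim \rho$. So $m - m_0$ is continuous, vanishes on the closed set $\{\ell = 0\}$, and has an integrable derivative on its complement.
It is therefore absolutely continuous, with zero derivative almost everywhere on $\{\ell = 0\}$.
On that set $S = N$ and $\psi_\ell = 1$, so $m' = \int N\psi_\ell\ud x - g_x(\tau, 0)$. This proves \eqref{eq:m}.
\end{proof}

\subsection{The difference of two flows}
Let $G \in L^1\cap L^2$. A \emph{flow with data $G$} is a flow on an interval $[0, \tau_0]$ with $\delta = 0$, $\mu(0) = 0$ and $g_x(0) = G$.
We call it \emph{admissible} if $J \equiv 0$. The following estimate is the heart of the paper.

\begin{proposition}
\label{prop:diff}
For $i = 1, 2$, let $(\mu_i, g_i)$ be flows on $[0, \tau_0]$ with data $G_i$ and $\|g_i\|_\cP \leq \eps$. Put $h := g_1 - g_2$ and $D := \sup_\tau(|\Delta\mu| + \|h_x\|_1)$. Then
\[
\sup_\tau\big(|\Delta\mu + 2\Delta J| + \|h_x\|_1\big) \lesssim \Xi := \eps D + |\Delta\alpha(\tau_0)| + \|\Delta G\|_1.
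\]
\end{proposition}
\begin{proof}
We know that $D < \infty$. If $D = 0$ the flows coincide, so assume $D > 0$. Note that $|h| \leq D$ and $|\Delta\Phi| \lesssim D$.
Write $\ell_i = \mu_i^2$, $p = p_1 + p_2$, $\bar g = |g_1| + |g_2|$ and $\bar\Phi = |\Phi_{\mu_1}| + |\Phi_{\mu_2}|$.
Define $\Theta$ as in \eqref{eq:Theta} with $\bar\Phi$ and $\bar g$; it still satisfies $\iint\Theta \lesssim \eps^2$.
In this proof, $\rho$ and $\ell$ denote the auxiliary scale
\[
\rho := |\mu_1| + D,\qquad \ell := \rho^2.
\]
Then $\rho > 0$, $|\rho'| \lesssim p$ and $0 \leq \rho - |\mu_i| \leq 2D$.
On the set $\cC := \{\tau : |\mu_1| \geq 2D\}$, the numbers $\mu_1$ and $\mu_2$ have the same sign and $|\mu_i| \geq \rho/3$. Outside $\cC$ we have $\rho \leq 3D$.

\emph{Step 1: the equation for $h$.} Since $N$ is a polynomial in $\Phi$ and $g$, the mean value theorem gives
\begin{equation}
\label{eq:DN0}
|\Delta N| \lesssim x^{-4}\bar\Phi^3\bar g|h| + D\Theta \lesssim Dx^{-4}(\bar\Phi^3\bar g + \bar g^4).
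\end{equation}
On $\cC$ we have $x^{-4}\bar\Phi^3\bar g \lesssim \rho^{-1}p\,\omega_\ell$. Outside $\cC$ we use $\bar\Phi \lesssim D$ and $|h| \leq \bar g$, which bound the first term by $D\Theta$. So, at all times,
\begin{equation}
\label{eq:DN}
|\Delta N| \lesssim \rho^{-1}p\,\omega_\ell|h| + D\Theta.
\end{equation}

On $\cC$, we have $|\log(\ell_i/\ell)| \lesssim D/\rho$. From \eqref{eq:Abound}, \eqref{eq:mu} and \eqref{eq:DN0} we read off
\[
|\Delta\gamma| \lesssim [h]_\ell + \frac D\rho[\bar g]_\ell \lesssim \frac D\ell,\qquad |\Delta e| \lesssim \frac D\rho,\qquad \Big|\Delta\int N_iZ_{\ell_i}\ud x\Big| \lesssim \frac D\rho[\bar g]_\ell,
\]
where $\gamma_i := \gamma_{\ell_i}(g_i)$. Since $q_i = (1 + e_i)^{-1}(\int N_iZ_{\ell_i}\ud x - e_i\gamma_i)$ and $|e_i| \lesssim \rho[\bar g]_\ell$, it follows that
\begin{equation}
\label{eq:Dmu}
|\Delta q| \lesssim \frac D\rho[\bar g]_\ell,\qquad |\Delta\mu'| \lesssim [h]_\ell + \frac D\rho[\bar g]_\ell\qquad\text{on }\cC.
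\end{equation}

By \eqref{eq:S}, we have $(\partial_\tau - \partial_x)h_x = \cA_\ell h + F$, where
\[
F := (\cA_{\ell_1} - \cA_\ell)g_1 - (\cA_{\ell_2} - \cA_\ell)g_2 - \Delta(q_i\partial_x\psi_{\ell_i}) + \Delta N.
\]
We claim that
\begin{equation}
\label{eq:F}
|F| \lesssim \frac{Dp}{\rho}(\omega_\ell + \omega_{\ell_1} + \omega_{\ell_2}) + D\Theta.
\end{equation}
The term $\Delta N$ is covered by \eqref{eq:DN}. On $\cC$, the other terms are covered by \eqref{eq:Abound} and \eqref{eq:Dmu}.
Outside $\cC$ we have $D/\rho \geq 1/3$, and it suffices to bound each of them separately by \eqref{eq:Abound} and \eqref{eq:mubound}.

\emph{Step 2: the growing mode.} Let $\beta := \alpha_\ell(h)$. Then $|\beta| \lesssim D$, and \eqref{eq:lip} gives $\beta = \Delta\alpha + O(\eps D)$.
By \eqref{eq:test}, \eqref{eq:pair} and \eqref{eq:F},
\[
\Big|\beta' - \frac k\ell\beta\Big| = \Big|\int FY^*_\ell\ud x - \frac{2\rho'}{\rho}\int h_x(yY^{*\prime})_\ell\ud x\Big| \lesssim \frac{Dp}{\rho} + D\int\Theta\ud x.
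\]
Multiplying by $\beta$ and integrating in time, we obtain
\[
\|\beta/\rho\|_2^2 \lesssim \beta(\tau_0)^2 + \eps D\|\beta/\rho\|_2 + \eps^2D^2,\qquad\text{hence}\qquad\|\beta/\rho\|_2 \lesssim \Xi.
\]

\emph{Step 3: the remainder.} We have
\[
h - \cR\cK_\ell h = h^0 + \cR\big(F + 2k\ell^{-1}\beta\,\partial_xY_\ell\big).
\]
By \eqref{eq:F} and Step 2, the right hand side is a sum of two kinds of terms.
Those of the first kind are as in Lemma~\ref{lem:kernel}(ii), with $l \in \{\ell, \ell_1, \ell_2\}$ and $b = Dp/\rho + |\beta|/\ell$, so that $\|\rho b\|_2 \lesssim \Xi$.
Those of the second kind have a majorant $Q$ with $\|Q\|_1 \lesssim \|\Delta G\|_1 + D\iint\Theta \lesssim \Xi$.
Lemma~\ref{lem:kernel}(ii), (iii) and Lemma~\ref{lem:invert} with $j = 1$ give
\begin{equation}
\label{eq:hloc}
\|\rho[h]_\ell\|_2 \lesssim \Xi.
\end{equation}
By \eqref{eq:Abound}, $\cR\cK_\ell h$ is then also a term of the first kind. The $L^1$ bound in Lemma~\ref{lem:kernel}(ii) yields
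\begin{equation}
\label{eq:hL1}
\sup_\tau\|h_x\|_1 \lesssim \Xi.
\end{equation}

\emph{Step 4: the resonance.} We subtract the identities \eqref{eq:m} for the two flows.
By \eqref{eq:DN}, the pointwise bound in \eqref{eq:lip}, and $|N_2| \lesssim \sqrt x\,\Theta$,
\[
\Big|\Delta\int N_i\psi_{\ell_i}\ud x\Big| \lesssim p\rho[h]_\ell + D\int\Theta\ud x.
\]
On $\cC$, integration by parts in the definition of $n$ gives $|\Delta n| \lesssim \rho[h]_\ell + Dp$. With \eqref{eq:Dmu} and $|n_i| \lesssim |\mu_i|p$, this implies
\[
|\Delta(\mu'n)| \lesssim p\rho[h]_\ell + Dp^2.
\]
Outside $\cC$ the same bound holds, because $|\mu_i'n_i| \lesssim |\mu_i|p^2 \lesssim Dp^2$.
Since $\Delta m(0) = \int\Delta G$, the Cauchy--Schwarz inequality and \eqref{eq:hloc} give $|\Delta m + \Delta J| \lesssim \Xi$. Finally, by \eqref{eq:lip} and \eqref{eq:hL1},
\[
\Big|\Delta m - \frac12\Delta\mu\Big| = \Big|\int h_x\psi_{\ell_1}\ud x + \int\partial_xg_2\,(\psi_{\ell_1} - \psi_{\ell_2})\ud x\Big| \lesssim \Xi.\qedhere
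\]
\end{proof}

\begin{corollary}
\label{cor:cone}
Let $(\mu_i, g_i)$ be admissible flows on $[0, \tau_0]$ with the same data and $\|g_i\|_\cP \leq \eps$. Let $D(\tau)$ be the quantity $D$ for the interval $[0, \tau]$. Then
\begin{equation}
\label{eq:cone}
D(\tau) \sim |\Delta\alpha(\tau)|\qquad\text{and}\qquad D(\tau) \lesssim \eps|\mu_1(\tau)|\qquad\text{for all }\tau \in (0, \tau_0].
\end{equation}
If $\mu_1 \neq 0$ on $(0, \tau_0]$, then either the two flows coincide, or $\Delta\alpha$ does not vanish on $(0, \tau_0]$ and
\begin{equation}
\label{eq:growth}
\frac{\vd}{\vd\tau}\log|\Delta\alpha| = \frac{k + O(\eps)}{\mu_1^2}.
\end{equation}
\end{corollary}
\begin{proof}
Proposition~\ref{prop:diff} on $[0, \tau]$ gives $D \lesssim |\Delta\alpha|$, and \eqref{eq:lip} gives the reverse inequality.
Also $|\Delta\alpha| \lesssim \eps(|\mu_1| + |\mu_2|) \leq \eps(2|\mu_1| + D)$. This proves \eqref{eq:cone}.

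Assume now that $\mu_1 \neq 0$. By \eqref{eq:cone}, the time $\tau$ belongs to the set $\cC$ associated with $[0, \tau]$, and $\rho \sim |\mu_1|$, $\ell \sim \ell_1$ at that time.
We subtract the equations \eqref{eq:alpha} and check that
\begin{equation}
\label{eq:Dalpha}
\Big|\Delta\alpha' - \frac{k}{\ell_1}\Delta\alpha\Big| \lesssim \frac{\eps D}{\ell_1}.
\end{equation}
For the first term, $|\alpha_2\,\Delta(\ell_i^{-1})| \lesssim \eps D/\ell$. For the second, \eqref{eq:DN0}, \eqref{eq:N} and Hardy's inequality give
\begin{gather*}
\int|\Delta N||Y^*_{\ell_1}|\ud x \lesssim \frac D\ell\int x^{-3}(\bar\Phi^3\bar g + \bar g^4)\ud x \lesssim \frac{\eps D}{\ell}, \\
\int|N_2||\Delta Y^*_{\ell_i}|\ud x \lesssim \frac{\eps^2D}{\rho}\int x^{-3/2}\min(1, x/\ell)\ud x \lesssim \frac{\eps^2D}{\ell}.
\end{gather*}
In the third term, the factor $\mu_i'/\mu_i$ is $O(\eps/\ell)$, and its difference is $O(D/\rho^3)$ by \eqref{eq:Dmu}. The integral is $O(\eps\rho)$, and its difference is $O(D)$.
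This proves \eqref{eq:Dalpha}. As $D \lesssim |\Delta\alpha|$, Gronwall's lemma shows that $\Delta\alpha$ vanishes either everywhere or nowhere on $(0, \tau_0]$.
In the first case $D \equiv 0$, and in the second we get \eqref{eq:growth}.
\end{proof}

\subsection{Construction of flows}
\label{ssec:constr}
\begin{proposition}
\label{prop:exist}
Let $G \in L^1\cap L^2$, $\|G\|_2 \leq \eps$, $\tau_0 > 0$ and $|\vartheta| \leq \eps$. There is an admissible flow on $[0, \tau_0]$ with data $G$ such that
\[
\|g\|_\cP \lesssim \eps,\qquad |\alpha| \leq \eps|\mu|\ \text{ on }[0, \tau_0],\qquad \alpha(\tau_0) = \vartheta|\mu(\tau_0)|.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the regularized system.} Let $0 < \delta \leq 1$, $g_0(x) := \int_0^xG$ and $|\theta| \leq \eps$. We solve \eqref{eq:flow} with
\[
\mu(0) = 0,\qquad g(0) = g_0 - \zeta_{\delta^2}(g_0)\psi_{\delta^2} + \big(\theta\delta - \alpha_{\delta^2}(g_0)\big)Y_{\delta^2}.
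\]
These data satisfy the constraint, and $\alpha(0) = \theta\rho(0)$.
Both coefficients are $O(\eps\delta)$, so $\|g_x(0)\|_2 \lesssim \eps$ and $\|g_x(0) - G\|_1 \lesssim \eps\delta$.
By Propositions~\ref{prop:local} and \ref{prop:apriori}, the flow exists and satisfies $\|g\|_\cP \lesssim \eps$ as long as $|\alpha| \leq \eps\rho$.
By \eqref{eq:alphabound}, $|\alpha/\rho|$ has a positive derivative whenever it equals $\eps$.

Stop the flow at the first time when $|\alpha| = \eps\rho$, or at $\tau_0$ if that comes earlier.
By this transversality, the value of $\alpha/\rho$ at the stopping time is a continuous function of $\theta \in [-\eps, \eps]$, and it equals $\pm\eps$ at $\theta = \pm\eps$.
Choose $\vartheta_\delta \in (-\eps, \eps)$ with $\vartheta_\delta \to \vartheta$.
The intermediate value theorem gives a flow $(\mu^\delta, g^\delta)$ on all of $[0, \tau_0]$ with $|\alpha| \leq \eps\rho$ and $\alpha(\tau_0) = \vartheta_\delta\rho(\tau_0)$.

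\emph{Step 2: the limit.} By \eqref{eq:mubound}, $\mu^\delta$ is bounded in $H^1$. By \eqref{eq:out} and the bound on the majorants, the functions $g^\delta$ are uniformly H\"older continuous.
Along a sequence $\delta \to 0$, we thus have $\mu^\delta \to \mu$ uniformly and weakly in $H^1$, $g^\delta \to g$ locally uniformly, and the majorants converge weakly in $L^2$.
So $\|g\|_\cP \lesssim \eps$, and $g^\delta_x(\tau) \rightharpoonup g_x(\tau)$ in $L^2$ for each $\tau$.

The functions $\ell^{-2}U_\ell$, $\partial_x\psi_\ell$ and $\Phi$ converge locally uniformly in $\{x > 0\}$, whether or not $\mu$ vanishes. Hence the equation in \eqref{eq:flow} passes to the limit.
So do the constraint and, by \eqref{eq:lip}, the conditions on $\alpha$. Thus $(\mu, g)$ is a flow with data $G$.

\emph{Step 3: admissibility.} For $\delta > 0$, identity \eqref{eq:m} holds with $J = 0$. We pass to the limit in each of its terms.
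By \eqref{eq:duhamel} and \eqref{eq:N}, $\int_R^\infty|g_x^\delta|\ud x \to 0$ as $R \to \infty$, uniformly along our sequence. Together with \eqref{eq:lip}, this gives $m^\delta(\tau) \to m(\tau)$.
The double integral of $N\psi_\ell$ converges, because by \eqref{eq:Theta} and \eqref{eq:N} the regions $x < R^{-1}$ and $x > R$ contribute $O_{\tau_0}(R^{-1/2})$.

On $\{\mu \neq 0\}$, the functions $n^\delta$ are bounded and converge pointwise to $n$.
On $\{\mu = 0\}$, the bound $|n^\delta| \lesssim \rho^\delta p^\delta$ shows that they tend to $0$ in $L^2$.
So $n^\delta \to n$ in $L^2$, and the integral of $(\mu^\delta)'n^\delta$ converges.
The limit therefore satisfies \eqref{eq:m} without the term $J$. Comparing with Lemma~\ref{lem:m}, we get $J \equiv 0$.
\end{proof}

\subsection{From flows to solutions and back}
Fix $\bs u_0^* \in \cE$. Since $u^{*5} \in L^1L^2$ near $t = 0$, integration along the lines $\tau + x = \mathrm{const}$ shows that $w^*$ has an $L^2$ majorant near $\tau = x = 0$.
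In particular $w_x^*(0, \cdot)$ is square integrable near $0$.

\begin{definition}
\label{def:gen}
A \emph{local flow} with profile $\bs u_0^*$ is a pair $(\mu, g)$, defined on a triangle $\{\tau, x \geq 0,\ \tau + x \leq x_0\}$, such that:
\begin{itemize}
\item $\mu \in H^1$, $\mu(0) = 0$, and $g$ has an $L^2$ majorant;
\item $w = \Phi_\mu + g$ solves \eqref{eq:w} for $x > 0$, and $w(0, \cdot) = w^*(0, \cdot)$;
\item $\zeta_{\mu^2}(g) = 0$ for all small $\tau$ with $\mu(\tau) \neq 0$.
\end{itemize}
It is a \emph{generalized solution} if, in addition, $g_x(\tau, 0) = 0$ for almost every small $\tau$ with $\mu(\tau) = 0$.
Pairs which agree near $\tau = x = 0$ are identified.
\end{definition}
The third condition makes sense on a triangle because $Z$ has compact support and $\mu(\tau)^2 = o(\tau)$. The pair $(0, w^*)$ is always a local flow.

Given $\eps$, we choose $x_1 > 0$ so small that
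\begin{equation}
\label{eq:G}
G := w_x^*(0, \cdot)\mathbf 1_{(0, x_1)}\qquad\text{satisfies}\qquad\|G\|_2 \leq \eps.
\end{equation}
A flow with data $G$ restricts to a local flow. The converse also holds.

\begin{lemma}
\label{lem:extend}
Every local flow agrees near $\tau = x = 0$ with a flow on some interval $[0, \tau_0]$ which has data $G$ and satisfies $\|g\|_\cP \lesssim \eps$.
For a generalized solution, this flow is admissible.
\end{lemma}
\begin{proof}
Decrease $x_0 \leq x_1$ until $\mu'$ and a majorant of $g$ have $L^2$ norms at most $\eps$ on $(0, x_0)$, and take $\tau_0 \leq x_0/2$ small.
We keep $\mu$, we keep $g$ on $\{\tau + x \leq x_0\}$, and we solve \eqref{eq:duhamel} for $g$ in the rest of the strip $0 \leq \tau \leq \tau_0$.

In that region $x \geq x_0/2$. Since $|\partial_x\psi_\ell| \lesssim 1/x$, the term $\mu'\partial_x\psi_\ell$ is $O(\eps)$ in $L^1_\tau L^2_x$.
On a ball $\|g\|_\cP \leq C\eps$ we have $|\Phi| + |g| \lesssim \eps\sqrt x$, so the other terms of $S$ depend on $g$ with Lipschitz constant $O(\eps^4x^{-2})$.
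By Hardy's inequality, $\|x^{-2}h\|_{L^1_\tau L^2(x \geq x_0/2)} \lesssim \|h\|_\cP$. The problem is therefore a contraction on that ball.
The constraint and the trace $g_x(\tau, 0)$ involve only the part of $g$ which we kept.
\end{proof}

\begin{lemma}
\label{lem:equiv}
\begin{enumerate}
\item[(i)] Let $(\mu, g)$ be a flow on $[0, \tau_0]$ with data $G$, where $\tau_0 \leq x_1/2$, $\|g\|_\cP \lesssim \eps$, and $\mu \neq 0$ on $(0, \tau_0]$.
Put $u := (\Phi_\mu + g)/(\kappa r)$ for $r \leq |t|$, and $u := u^*$ for $r \geq |t|$.
Then $u$ is a solution on $[-\tau_0, 0)$, and it satisfies \eqref{eq:bubble} with $\iota\kappa\sqrt{3\lambda(t)} = \mu(-t)$.
\item[(ii)] Every element of $\cB(\bs u_0^*)$ comes from a generalized solution with $\mu \neq 0$ for small $\tau > 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\|\bs v\|_\cE^2 = 4\pi\int(|\partial_r(rv)|^2 + |r\dot v|^2)\ud r$, as well as $\partial_t = -\partial_\tau$ and $\partial_r = -\partial_\tau + 2\partial_x$.
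On the slice $t = -s$, $r \leq s$, we have $\tau = s - r$ and $\tau + x = s + r$. By \eqref{eq:out},
\[
|\partial_{t, r}g| \lesssim P(s + r) + P(s - r) + p(s - r).
\]
Since $\psi$ is bounded and $|\partial_x\psi_\ell| \lesssim 1/x$,
\[
|\partial_t\Phi_\mu| + \big|\partial_r\big(\Phi_{\mu(s - r)}(2r) - \Phi_{\mu(s)}(2r)\big)\big| \lesssim |\mu'(s - r)| + r^{-1}|\mu(s - r) - \mu(s)|.
\]
Both right hand sides tend to $0$ in $L^2(0, s)$ as $s \to 0$; for the last term we use Hardy's inequality.
The energy of $u^*$ in $r \leq s$ tends to $0$. So does that of $W_\lambda$ in $r \geq s$, because $\mu(s)^2 = o(s)$. This proves \eqref{eq:bubble}.

Inside the cone, $|g|/x \leq \frac{1}{2r}\int_{s - r}^{s + r}P$. The right hand side is a free wave of finite energy, so it belongs to $L^5L^{10}$.
The function $|\Phi_\mu|/x \leq \min(1/|\mu|, |\mu|/x)$ is bounded there when $t$ stays away from $0$. Thus $u \in L^5_{\mathrm{loc}}L^{10}$.
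The function $ru$ is continuous and vanishes at $r = 0$. It solves the equation on both sides of the characteristic $r = |t|$, hence across it.
By uniqueness for the linear wave equation with source $u^5 \in L^1_{\mathrm{loc}}L^2$, it is a solution in the usual sense.

(ii) Let $\bs u \in \cB(\bs u_0^*)$. Cutting off $\bs u_0^*$ at a small radius, we may assume that $\|\bs u_0^*\|_\cE \leq \eps$.
For small $|t|$, this changes $u^*$ and $u$ only away from the cone. Then $\|\bs u(t) - \iota\bs W_{\lambda(t)}\|_\cE \leq 2\eps$ on some interval $[-\tau_0, 0)$.

Fix $\tau \in (0, \tau_0]$, and let $\Omega_\tau := \{t \leq -\tau,\ r \geq -t - \tau\}$.
The norm of $W_\lambda$ in $L^5L^{10}(\Omega_\tau)$ is finite and independent of $\lambda$ and $\tau$.
We apply the standard Strichartz perturbation argument to the equation for $u - \iota W_{\lambda(-\tau)}$, with the nonlinear terms cut off to $\Omega_\tau$.
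It extends $u$ to $\Omega_\tau$, with
\[
\big\|u^5 - \iota W_{\lambda(-\tau)}^5\big\|_{L^1L^2(\Omega_\tau)} \lesssim \eps.
\]
By finite speed of propagation, these extensions agree with $u$ and with one another. So $w$ is defined on $(0, \tau_0]\times[0, \infty)$.
We integrate \eqref{eq:w} along the rays $r - t = \mathrm{const}$, starting from the slice $t = -\tau$, and use Minkowski's inequality. This gives
\[
\|w_x(\tau) - \partial_x\Phi_{\wt\mu(\tau)}\|_2 \lesssim \eps,\qquad \wt\mu(\tau) := \iota\kappa\sqrt{3\lambda(-\tau)}.
\]
The same integration shows that $w$ has an $L^2$ majorant on $[\tau_1, \tau_0]$ for each $\tau_1 > 0$.

The function $(\tau, \mu) \mapsto \zeta_{\mu^2}(w(\tau) - \Phi_\mu)$ is of class $C^1$ for $\mu \neq 0$, by \eqref{eq:test}.
At $\mu = \wt\mu$ it is $O(\eps|\wt\mu|)$, and its derivative in $\mu$ is $-1 + O(\eps + |\mu/\wt\mu - 1|)$.
The implicit function theorem gives a $C^1$ zero $\mu(\tau) = (1 + O(\eps))\wt\mu(\tau)$.
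With $g := w - \Phi_\mu$, we obtain a flow on each $[\tau_1, \tau_0]$ which satisfies $\|g_x(\tau)\|_2 \lesssim \eps$, and hence $|\alpha| \lesssim \eps|\mu|$.
By Proposition~\ref{prop:apriori} and \eqref{eq:mubound}, $\|g\|_\cP + \|\mu'\|_2 \lesssim \eps$, uniformly in $\tau_1$.

Let $\tau_1 \to 0$ and take a weak limit of the majorants. Since $\mu(\tau) \to 0$ and $u = u^*$ on the cone, $(\mu, g)$ is a generalized solution.
\end{proof}

\subsection{Differential inequalities and conclusion}
In this section $G$ is given by \eqref{eq:G}, and generalized solutions are extended to flows by Lemma~\ref{lem:extend}.

\begin{proof}[Proof of Theorem~\ref{thm:line}, part (2)]
Let $(\mu_1, g_1)$ and $(\mu_2, g_2)$ be the flows of $\bs u$ and $\wt{\bs u}$, on a common interval $[0, \tau_0]$.
Formula \eqref{eq:bubble} determines $\iota$, and it determines $\lambda$ up to a factor $1 + o(1)$.
So Lemma~\ref{lem:equiv}(i) gives $\mu_1(-t) = (1 + o(1))\iota\kappa\sqrt{3\lambda(t)}$, and likewise for $\mu_2$.
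By \eqref{eq:cone}, $\mu_2/\mu_1 = 1 + O(\eps)$. As $\eps$ is arbitrary, $\wt\iota = \iota$ and $\wt\lambda/\lambda \to 1$.

Let $d(t)$ be the left hand side of \eqref{eq:rate}. For any two distinct admissible flows with $\mu_1 \neq 0$, we claim that
\begin{equation}
\label{eq:dD}
d(-\tau) \sim D(\tau)\qquad\text{for small }\tau.
\end{equation}
The upper bound follows from $|\Delta w| \lesssim D$. For the lower bound, recall that $\Delta\alpha = \alpha_{\ell_1}(h) + O(\eps D)$ by \eqref{eq:lip}.
Since $\alpha(\psi) = 0$, Taylor's formula gives $\alpha_{\ell_1}(\Delta\Phi) = O(D^2/|\mu_1|) = O(\eps D)$. By the decay of $Y^{*\prime}$,
\[
D(\tau) \lesssim |\Delta\alpha(\tau)| \lesssim \sup_{x \leq R\ell_1(\tau)}|\Delta w(\tau, x)| + (\eee^{-cR} + \eps)D(\tau).
\]
Fixing a large absolute constant $R$, we get $D(\tau) \lesssim d(-\tau')$ with $\tau' := \tau + R\ell_1(\tau)$.
Since $|\ell_1'| \lesssim \eps$, \eqref{eq:cone} and \eqref{eq:growth} give $D(\tau') \lesssim D(\tau)$. Every small $\tau' > 0$ arises in this way, so \eqref{eq:dD} holds.

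Our two flows are distinct, so \eqref{eq:cone}, \eqref{eq:growth} and \eqref{eq:dD} give
\[
\log d(t) = -(k + O(\eps))\int_{-t}^{\tau_0}\frac{\vd\sigma}{\mu_1(\sigma)^2} + O(1)\qquad\text{as }t \to 0^-.
\]
The integral diverges, because $\mu_1(\sigma)^2 = o(\sigma)$. Moreover $k/\mu_1(-t)^2 = (\nu + o(1))/\lambda(t)$. Letting $\eps \to 0$, we obtain \eqref{eq:rate}.
\end{proof}

By \eqref{eq:dD}, distinct admissible flows with data $G$ and $\mu \neq 0$ give distinct solutions. We use this in both remaining proofs.

\begin{proof}[Proof of Theorem~\ref{thm:line}, part (1)]
There is an absolute constant $C_1 \geq 1$ such that all flows given by Lemma~\ref{lem:extend} satisfy $|\alpha| \leq \eps'|\mu|$, where $\eps' := C_1\eps$.
Fix one element of $\cB(\bs u_0^*)$. Its flow is defined on some $[0, \tau_0]$ with $\tau_0 \leq x_1/2$, and its parameter $\mu$ does not vanish on $(0, \tau_0]$.
Let $\tau_n := 2^{-n}\tau_0$.

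For $|\vartheta| \leq \eps'$, Proposition~\ref{prop:exist} with $\eps'$ in place of $\eps$ gives an admissible flow on $[0, \tau_n]$ with $\alpha(\tau_n) = \vartheta|\mu(\tau_n)|$.
Comparing it with the fixed flow by \eqref{eq:cone}, we see that $\mu \neq 0$ on $(0, \tau_n]$.
By Lemma~\ref{lem:equiv}(i), it defines a solution $\bs u_{n, \vartheta} \in \cB(\bs u_0^*)$ which exists on $[-\tau_n, 0)$.
For two admissible flows satisfying terminal conditions of this form, \eqref{eq:cone} gives
\[
D(\tau_n) \lesssim |\Delta\vartheta||\mu_1(\tau_n)| + \eps'D(\tau_n),\qquad\text{hence}\qquad D(\tau_n) \lesssim |\Delta\vartheta||\mu_1(\tau_n)|.
\]
So $\vartheta$ determines the flow, and $\vartheta \mapsto r(u_{n, \vartheta} - u^*)$ is continuous in $L^\infty$. This map is injective, since the flow determines $\vartheta$.

By \eqref{eq:alphabound}, $|\alpha/\mu|$ is strictly increasing at any time where it equals $\eps'$. As $|\alpha| \leq \eps'|\mu|$ on $[0, \tau_n]$, the inequality is strict at $\tau_{n + 1}$.
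By uniqueness, $\bs u_{n, \vartheta} = \bs u_{n + 1, f_n(\vartheta)}$, where $f_n: [-\eps', \eps'] \to (-\eps', \eps')$ is continuous and injective.
By Lemmas~\ref{lem:equiv}(ii) and \ref{lem:extend}, and again by uniqueness, every element of $\cB(\bs u_0^*)$ has the form $\bs u_{n, \vartheta}$ for $n$ large.

Thus $\cB(\bs u_0^*)$ is an increasing union of compact arcs, each lying in the interior of the next.
Identifying the $n$-th arc with $[-n - 1, n + 1]$, compatibly with the preceding ones, gives the required bijection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Proposition~\ref{prop:exist} gives a generalized solution $(\mu_1, g_1)$.

Suppose that $\mu_1 \neq 0$ for small $\tau > 0$. By \eqref{eq:cone}, the same is true of every generalized solution.
Lemma~\ref{lem:equiv} then identifies the generalized solutions with the elements of $\cB(\bs u_0^*)$, and we are in case (a).

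Suppose instead that $\mu_1(\tau_n) = 0$ for a sequence $\tau_n \to 0^+$. For any other generalized solution, \eqref{eq:cone} gives $D(\tau_n) = 0$ for large $n$, so the two coincide.
By Lemma~\ref{lem:equiv}(ii), $\cB(\bs u_0^*)$ is empty, and we are in case (b).

To prove \eqref{eq:M}, apply Proposition~\ref{prop:diff} on $[0, \tau]$ to a generalized solution $(\mu, g)$ and to the extension of the local flow $(0, w^*)$.
For the latter, $\alpha \equiv 0$ and $2J(\tau) = 2\int_0^\tau w_x^*(\sigma, 0)\ud\sigma = M(\tau)$. Since $|\Delta\alpha| \lesssim \eps|\mu| \leq \eps D$, we obtain
\[
\sup_{[0, \tau]}\big(|\mu - M| + \|h_x\|_1\big) \lesssim \eps D.
\]
In particular $D \lesssim \max_{[0, \tau]}|M|$. Hence $|\mu(\tau) - M(\tau)| \lesssim \eps\max_{[0, \tau]}|M|$ for small $\tau$, and $\eps$ is arbitrary.
\end{proof}

\appendix
\section{Cauchy theory for the regularized system}
\begin{proposition}
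\label{prop:local}
There are absolute constants $\eps, c > 0$ with the following property. Let $\delta > 0$ and $\mu_0 \in \bR$, and let $g_0$ satisfy $g_0(0) = 0$, $\|g_0'\|_2 \leq \eps$ and $\zeta_{\mu_0^2 + \delta^2}(g_0) = 0$.
Then there is a unique flow on $[0, c\delta^2]$ with initial value $(\mu_0, g_0)$ and $\|g\|_\cP \leq 2\eps$. It depends continuously on $(\mu_0, g_0') \in \bR\times L^2$.
\end{proposition}
\begin{proof}
We look for a fixed point of
\[
(\mu, g) \mapsto \Big(\mu_0 + \int_0^\tau\Gamma(\mu, g)\ud\sigma,\ g^0 + \cR S\Big),
\]
where $\Gamma$ is defined in \eqref{eq:mu} and replaces $\mu'$ in $S$.
We work on the complete set of continuous pairs with $|\mu - \mu_0| \leq \delta$ and $\|g\|_\cP \leq 2\eps$, with the distance $\mathsf d := \delta^{-1}\sup|\Delta\mu| + \|\Delta g\|_\cP$.
On this set all values of $\rho$ are comparable, and $\rho \geq \delta$.

Formula \eqref{eq:mu} gives $|\Gamma| \lesssim \eps/\delta$ and $|\Delta\Gamma| \lesssim \mathsf d/\delta$. Since $|\Phi| + \rho|\partial_\mu\Phi| \lesssim \rho\varphi_\ell$, Young's inequality gives
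\[
|\partial_gN| \lesssim \ell^{-2}U_\ell + x^{-4}g^4,\qquad |N| + \rho|\partial_\mu N| \lesssim \ell^{-2}U_\ell|g| + x^{-4}|g|^5.
\]
We have $\|\ell^{-2}U_\ell g\|_2 \lesssim \delta^{-2}\|g_x\|_2$ by Hardy's inequality, and $\|\partial_x\psi_\ell\|_2 \lesssim \delta^{-1}$.
We estimate the quintic terms by Lemma~\ref{lem:max} and all the others in $L^1_\tau L^2_x$. This yields
\[
\|S^\sharp\|_2 \lesssim (c + \eps^4)\eps,\qquad \|(\Delta S)^\sharp\|_2 \lesssim (c + \eps^4)\mathsf d.
\]
For $c$ and $\eps$ small, the map is therefore a contraction, and its fixed point depends continuously on the data.
By \eqref{eq:test} and \eqref{eq:pair}, the fixed point satisfies $\frac{\vd}{\vd\tau}\zeta_\ell(g) = -\ell^{-1}\zeta_\ell(g)$, so the constraint is preserved.
Conversely, by \eqref{eq:mu} every flow with $\|g\|_\cP \leq 2\eps$ is a fixed point.
\end{proof}

\end{document}
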